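\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The KPZ exponent of the generalized\\ Asymmetric Exclusion Process ASEP$(q,j)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the self-dual exclusion process ASEP$(q,j)$ of Carinci, Giardin\`a, Redig and Sasamoto, for arbitrary fixed $q\in(0,1)$ and $2j\in\mathbb N$. For $j\ge1$ neither its equilibria nor its flux are explicit. We show that there is an equilibrium at every density, with at most diffusive density fluctuations. For almost every density, the fluctuations of the current across a characteristic are $O(t^{1/3})$. For binomial initial data they have exactly this order wherever the flux has a non-zero second derivative. Without any assumption on the flux, the cube of their standard deviation, integrated over the density, lies between $ct$ and $Ct\log t$. The proof rests on a self-duality function with a marked bond, at which the dual configuration is cut in two.
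\end{abstract}

\section{Introduction}

\subsection{Motivation}
Consider a driven lattice gas on $\Z$ with flux $G(\rho)$, and an observer who moves at the characteristic speed $G'(\rho)$. Kardar--Parisi--Zhang (KPZ) scaling theory predicts that the current seen by the observer has a standard deviation $\sigma_t$ with $\sigma_t^3$ proportional to $|G''(\rho)|\,t$, see \cite{KMH}. The microscopic rules should affect only the constant.

The ASEP$(q,j)$ was constructed in \cite{CGRS} as a version of the asymmetric simple exclusion process (ASEP) that allows $2j$ particles per site and remains self-dual. One reason for wanting duality was its role in placing the ASEP in the KPZ class. However, \cite{CGRS} also found that for $j\ge1$ the process has no homogeneous product equilibrium, and no exact solution of its dual dynamics is available. Duality was used there to compute one exponential moment of the current, a quantity governed by large deviations.

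{\em We show that self-duality, with no solvability and no formula for the equilibria, is enough to reach the exponent $1/3$.}

\subsection{Previous results on current fluctuations}
\begin{itemize}
\item[a)] For the ASEP ($j=1/2$) the limit law is known from exact formulas \cite{TW}. Bal\'azs and Sepp\"al\"ainen \cite{BS} obtained the exponent by coupling, and \cite{BKS} extended their method to a class of processes with product equilibria. The product structure supplies both diffusive density fluctuations and a formula for the variance of the current.
\item[b)] Corwin, Shen and Tsai \cite{CST} proved that the ASEP$(q,j)$ converges to the KPZ equation when $q\to1$ together with the rescaling. We have found no bound of KPZ order in the literature for fixed $q$ and $j\ge1$.
\item[c)] For attractive processes with unknown equilibria the hydrodynamic limit is known \cite{Sep,BGRS}. In that theory the equilibria are indexed by a closed set of densities, which is not shown to be the whole interval. Recent work on non-solvable growth models establishes differentiability of the limit shape, see \cite{JRS} and its references, but does not identify exponents.
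\end{itemize}

\subsection{Informal description of the results}
Start the ASEP$(q,j)$ from a binomial product measure. We prove that the number of particles in $n$ sites has sub-Gaussian fluctuations of size $\sqrt n$, {\em uniformly in time}. This gives an equilibrium at every density and a concave flux $G$.

We then prove that $\sigma_t(\rho)\le C(\Lambda(\rho)t)^{1/3}$, where $\Lambda$ is essentially the maximal function of $-G''$ and is finite almost everywhere. The exponent is attained:
\[
ct\le\int_0^{2j}\sigma_t(\rho)^3\,d\rho\le Ct\log t .
\]
Up to the logarithm, this is the KPZ prediction integrated over the density. At a single density we obtain $\sigma_t\asymp t^{1/3}$ provided that $G''(\rho)$ exists and is not zero. We do not verify this proviso at any given density, and we do not identify a limit law.

\subsection{From self-duality to fluctuation exponents}
The proof has five steps.
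\begin{enumerate}
\item[i)] ({\em Slots}): Split each site into $K=2j$ slots. The process becomes a limit of ASEPs with $K$-periodic bond rates (Sect.~\ref{s:basic}).
\item[ii)] ({\em Marked duality}): Cut the dual configuration at a suitably moving marker. The duality relation then fails only at the marker, by an explicit term (Sect.~\ref{s:marked}).
\item[iii)] ({\em Insertion of a period}): Insert $K$ slots at the marker. This compares the particle numbers in $n$ and in $n+1$ sites, and yields the diffusive bound (Sect.~\ref{s:eq}).
\item[iv)] ({\em Decoupling}): Currents along two distant characteristics are nearly independent, while their difference is a density fluctuation. This gives the upper bound (Sect.~\ref{s:upper}).
\item[v)] ({\em Nearby densities}): Close densities transport the same initial fluctuations at different speeds. This gives the lower bounds (Sect.~\ref{s:lower}).
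\end{enumerate}
The main new ingredients are ii) and iii). The relation with the ASEP in i) is a form of Kuan's stochastic fusion \cite{Kuan}. Unmarked product duality functions of the kind we use appear in \cite{CFG}. Lemma~\ref{l:balance} is the monotonicity of densities used by Peres and Winkler \cite{PW}. The blocking measure argument in Proposition~\ref{p:basic} and the comparison with nearby densities follow \cite{BCS,BS}. Step iii) is related in spirit to the proof by Gu and Quastel \cite{GQ} of Brownian invariance for the KPZ equation.

\subsection{Organization of the paper}
Section~\ref{s:dual} develops the marked duality for periodic bond rates. Section~\ref{s:process} defines the ASEP$(q,j)$, gives its basic properties and states the main results. These are proved in Sections~\ref{s:eq}--\ref{s:lower}.

\medskip\noindent{\bf Notation.} We put $K=2j$ and $\tau=q^2$. Unless stated otherwise, $C$ and implied constants depend only on $K$ and $\tau$. We write $\|\cdot\|_p$ for the norm in $L^p(\P)$.

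\section{Self-duality with a marked bond}\label{s:dual}

\subsection{The slot process}
Fix rates $r_z>0$ with $r_{z+K}=r_z$. The {\em slot process} has configurations $a\in\{0,1\}^\Z$. Across bond $z$, which joins slots $z$ and $z+1$, the pattern $10$ becomes $01$ at rate $r_z$, and $01$ becomes $10$ at rate $\tau r_z$. Its height function satisfies $H(z)-H(z-1)=1-a(z)$. The first move raises $H(z)$ by one and the second lowers it.

We start from the Bernoulli measure with density $p\in(0,1)$, with $H_0(0)=0$. The law of $a_t$ is invariant under translation by $K$. Almost surely, each half-line contains infinitely many particles and holes.

\begin{lemma}\label{l:balance}
If $g\ge0$ is a function of $a$ that is unchanged by exchanging $a(z)$ and $a(z+1)$, then
\[
\E\big[g(a_t);\ (a_t(z),a_t(z+1))=10\big]\ge\tau\,\E\big[g(a_t);\ (a_t(z),a_t(z+1))=01\big].
\]
\end{lemma}
\begin{proof}
On a closed finite segment the weights $\tau^{-\sum za(z)}$ are reversible. For a fixed number of particles, the density of the Bernoulli measure with respect to these weights is a decreasing function of $H$. By reversibility the density at time $t$ is obtained by applying the semigroup, which preserves monotonicity in $H$. So a configuration with $10$ at bond $z$ has at least $\tau$ times the probability of the exchanged one. Now let the segment grow to $\Z$.
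\end{proof}

\subsection{Product functions}
Define
\[
F(z,n)=1-a(z)\,\tau^{H(z)-n},\qquad Q(z,n)=a(z)a(z+1)\,\tau^{2(H(z-1)-n)-1}.
\]
Put $u=1-F(z,n)$, $v=1-F(z+1,n+1)$ and $w=\tau^{H(z-1)-n}$. According to the pattern at bond $z$,
\begin{equation}\label{table}
(u,v)=(0,0),\ (w,0),\ (0,w),\ (w,w/\tau)\qquad\text{for }00,\ 10,\ 01,\ 11 .
\end{equation}
Hence $uv=Q(z,n)$ and
\begin{equation}\label{step}
F(z+1,n)-F(z,n)=u-\tau v=w\,(\one_{10}-\tau\one_{01}).
\end{equation}

A {\em chain} is a sequence of pairs of integers $(z_i,n_i)_{i\le N}$ such that $z_i<z_{i+1}$ and $n_{i+1}\le n_i+1$, and such that $z_i-i$ and $n_i-i$ are constant for all sufficiently negative $i$.

\begin{lemma}\label{l:chain}
For a chain, every partial product $\prod_{l\le i}F(z_l,n_l)$ lies in $[0,1]$. If it is non-zero, then $H(z_i)>n_i$.
\end{lemma}
\begin{proof}
We have $H(z_i-1)\ge n_i$ for very negative $i$, because $H(z)-z\to\infty$ as $z\to-\infty$. Whenever $H(z_i-1)\ge n_i$, the $i$-th factor lies in $[0,1]$. If moreover that factor is non-zero, then $H(z_i)>n_i$, and so $H(z_{i+1}-1)\ge n_{i+1}$. We conclude by induction.
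\end{proof}

Let $Y_i$ be independent variables on $\{0,1,\dots\}$ with $P(Y_i\ge y)=\tau^y$. By Lemma~\ref{l:chain}, for given $H$ and all $k\in\Z$,
\begin{equation}\label{softmin}
\prod_iF(z_i,n_i+k)=P(m>k),\qquad m=\min\{H(z_i)-n_i-Y_i:\ a(z_i)=1\}.
\end{equation}
These products are not monotone in the positions $z_i$, but their averages are.

\begin{lemma}\label{l:move}
Fix $z,n$ and a chain that avoids the slots $z$ and $z+1$. Evaluate
\[
S=\sum_{k\in\Z}Q(z,n+k)\prod_iF(z_i,n_i+k)
\]
at time $t$. Then $\E S$ does not decrease when one $z_i$ is increased by one, provided the result is again such a chain.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:chain} the sum $S$ is bounded. Let $y=z_i$, and let $P_k$ be the product without its $i$-th factor. By \eqref{step}, $S$ changes by $g\cdot(\one_{10}-\tau\one_{01})$, where the patterns refer to bond $y$ and
\[
g=\one_{\{a(y)\ne a(y+1)\}}\sum_kQ(z,n+k)\,P_k\,\tau^{H(y-1)-n_i-k}.
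\]
Because of the sum over $k$, $g$ is a function of $a$ alone. It is unchanged by the exchange at bond $y$.

Suppose that $a(y)\neq a(y+1)$ and that the product of the factors before the $i$-th is non-zero. Then $H(y-1)\ge n_i+k$, so $H(y+1)\ge n_{i+1}+k$. The induction in Lemma~\ref{l:chain} therefore restarts at $i+1$, and $P_k\ge0$. Thus $g\ge0$, and Lemma~\ref{l:balance} applies.
\end{proof}

\subsection{The marked dual process}\label{s:marked}
\begin{definition}
The {\em marked dual process} consists of particles $(x_i)_{i\le n}$, with $x_i<x_{i+1}$ and $x_i=i$ for very negative $i$, and of a marker $b\le n$. The particles follow the slot dynamics. When $x_b=z$ and $x_{b+1}=z+1$ for some $z$, the marker is called {\em active}. It then jumps to $b-1$ at rate $r_z$ and to $b+1$ at rate $\tau r_z$. Otherwise it stays put.
\end{definition}

For a gap $e\in\{0,K\}$, an integer twist $c\ge0$ and $k\in\Z$, define
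\begin{equation}\label{Phi}
\Phi^{e,c}_k=\prod_{i\le b}F(x_i,i+k)\prod_{i>b}F(x_i+e,\,i+k-c).
\end{equation}
This is the product along a chain. Let $\hat\Phi^{e,c}_k$ be the same product without the factors $b$ and $b+1$. For $c\ge2$ it is also the product along a chain, and so is non-negative. Let $\mathcal L$ and $\mathcal L'$ be the generators of $H$ and of the marked dual process.

\begin{proposition}[Marked self-duality]\label{p:dual}
If the marker is not active, then $\mathcal L'\Phi^{e,c}_k=\mathcal L\Phi^{e,c}_k$. If it is active and $x_b=z$, then
\begin{align}
(\mathcal L'-\mathcal L)\Phi^{0,c}_k&=r_z\,(1-\tau^c)(\tau-\tau^c)\,Q(z,b+k)\,\hat\Phi^{0,c}_k,\label{nogap}\\
(\mathcal L'-\mathcal L)\Phi^{K,2}_k&\le r_z\,\big[Q(z,b+k)+Q(z+K,b+k-2)\big]\,\hat\Phi^{K,2}_k.\label{gap}
\end{align}
\end{proposition}
\begin{proof}
The part $\mathcal L_z$ of $\mathcal L$ at bond $z$ affects only the factors at slots $z$ and $z+1$. By \eqref{table} and \eqref{step},
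\begin{align*}
\mathcal L_zF(z,n)&=r_z(u-\tau v)=r_z\,[F(z+1,n)-F(z,n)],\\
\mathcal L_zF(z+1,n+1)&=r_z(\tau v-u)=\tau r_z\,[F(z,n+1)-F(z+1,n+1)],
\end{align*}
and $\mathcal L_z[F(z,n)F(z+1,n+1)]=0$. Since the rates are $K$-periodic, the jumps of the dual particles match $\mathcal L$ bond by bond. The only exception is the pair $b,b+1$ when the marker is active.

In that case let $u,v$ be as in \eqref{table} for $(z,b+k)$, and let $u',v'$ be the same quantities for $(z+e,b+k-c)$. The two factors contribute $(1-u)(1-v')$. A jump of the marker turns this into $(1-u')(1-v')$ or into $(1-u)(1-v)$. So the marker contributes $r_z\hat\Phi^{e,c}_k$ times
\[
(u-u')(1-v')+\tau(1-u)(v'-v).
\]

If $e=0$, then $u'=\lambda u$ and $v'=\lambda v$ with $\lambda=\tau^c$. By \eqref{table} the corresponding term of $\mathcal L$ is $(1-\lambda)(u-\tau v)$. The difference is $(1-\lambda)(\tau-\lambda)uv$, which gives \eqref{nogap}.

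If $e=K$, the two bonds $z$ and $z+K$ contribute $(1-v')(u-\tau v)+(1-u)(\tau v'-u')$. The difference is
\[
(u'-\tau v)(v'-u)=u'v'+\tau uv-uu'-\tau vv'\le u'v'+uv .
\]
As $\hat\Phi^{K,2}_k\ge0$, this gives \eqref{gap}.
\end{proof}

\section{The ASEP$(q,j)$ and its current}\label{s:process}

\subsection{Process definition}
Put $\alpha(m)=(1-\tau^m)/(1-\tau^K)$.
\begin{definition}
The ASEP$(q,j)$ has configurations $\eta\in\{0,\dots,K\}^\Z$. A particle jumps from $x$ to $x+1$ at rate $R_x$, and from $x+1$ to $x$ at rate $L_x$, where
\[
R_x=\alpha(\eta_x)\,\alpha(K-\eta_{x+1}),\qquad L_x=\tau\,(1-\alpha(\eta_x))\,(1-\alpha(K-\eta_{x+1})).
\]
\end{definition}
These are the rates of \cite{CGRS} divided by the constant $q^{-1}[2j]_q^2$, where $[n]_q=(q^n-q^{-n})/(q-q^{-1})$.

The height function satisfies $h(x-1)-h(x)=\eta_x$. A jump from $x$ to $x+1$ raises $h(x)$ by one, and the reverse jump lowers it. We write $h(x)=h(\lfloor x\rfloor)$ for real $x$. With the normalization $h_0(0)=0$, the variable $h_t(vt)$ is the net current seen up to time $t$ by an observer of speed $v$.

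We use the following graphical construction. Each site has places $1,\dots,K$, of which the first $\eta_x$ count as occupied. Each bond $(x,x+1)$ has a clock of rate $1+\tau$. When it rings, draw independent $I,I'$ with distribution function $\alpha$. Select place $I$ at $x$ and place $K+1-I'$ at $x+1$. With probability $1/(1+\tau)$ the attempt is to the right, and otherwise it is to the left. A particle moves if the selected place of departure is occupied and the selected place of arrival is vacant. The word {\em clocks} includes all these marks. Initial data are always independent of the clocks.

\subsection{Basic properties}\label{s:basic}
Let $\beta_\rho$ be the product measure with binomial$(K,\rho/K)$ marginals.

\begin{proposition}\label{p:basic}
\begin{itemize}
\item[a)] Common clocks preserve the order of configurations and the order of heights. The latter holds bond by bond, so it holds in a space-time region if it holds initially and along the sides. Influence travels no faster than a Poisson process of rate $2$.
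\item[b)] Take $p=\rho/K$, $r_z=1$ for $z\in K\Z$, and $r_z=N$ otherwise. As $N\to\infty$, the particle numbers at time $t$ in the blocks $\{K(x-1)+1,\dots,Kx\}$ converge in law to the ASEP$(q,j)$ started from $\beta_\rho$.
\item[c)] Let $f_0,g_0$ be height functions whose configurations are ordered, and let $k_0=\min(f_0,g_0)$. Evolve all three with common clocks. For every $(x,t)$,
\[
\P\big(k_t(x)\le\min(f_t(x),g_t(x))-n\big)\le Ce^{-n/C}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Item a) is read off from the construction.

For b) and c), arrange $r$ particles in $m$ slots with weight $\tau^{\#\{\text{pairs with a particle left of a hole}\}}$. The $q$-Pascal rule gives
\begin{equation}\label{pascal}
P(\text{last slot occupied})=\frac{1-\tau^r}{1-\tau^m},\qquad P(\text{first slot vacant})=\frac{1-\tau^{m-r}}{1-\tau^m}.
\end{equation}
On a finite segment, b) follows from \eqref{pascal} with $m=K$ and the averaging principle for finite Markov chains. Influence between blocks passes only through bonds with $r_z=1$, so the passage to $\Z$ is uniform in $N$.

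For c), let $\xi\le\zeta$ be the configurations of $f$ and $g$. Then $n_t(x)=f_t(x)-g_t(x)$ is non-decreasing in $x$. We may assume that $n_0$ takes both signs. Give the $\zeta_x-\xi_x$ discrepancies at $x$ the labels in $(n_t(x-1),n_t(x)]$. The configuration $\eta$ of $k$ lies between $\xi$ and $\zeta$. Colour $\eta_x-\xi_x$ of the labels at $x$ red and the others blue. Then
\[
f_t(x)-k_t(x)=W_t(n_t(x)),
\]
where $W_t(n)$ counts the red labels up to $n$, and $W_0(n)=n^+$.

At each ring, record whether each selected place is occupied in $\xi$, vacant in $\zeta$, or a discrepancy. Record also the direction, unless both places are discrepancies. These records determine $f$ and $g$, and we condition on them.

Let $\pi$ be the product measure under which label $n$ is red with probability $1/(1+\tau^n)$. Suppose that a selected place is one of $m$ discrepancies at its site, $r$ of which are red. At site $x$ it is red with the first probability in \eqref{pascal}. At site $x+1$ it is blue with the second. The update can therefore be performed as follows. Resample from $\pi$ the colours at each of the two sites, given their number. Then select the last label at $x$ or the first label at $x+1$, as appropriate. If only one label is selected, the order of the labels is unaffected. If two are selected, their colours are resampled from $\pi$ given their number.

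So the colours evolve by heat-bath updates for $\pi$ on intervals of labels. These updates preserve $\pi$ and can be coupled monotonically in $W$. Run them also on a colouring $W^*$ with initial law $\pi$. Let $\Gamma_t$ count its red labels $n\le0$ and its blue labels $n\ge1$. Then $|W_t^*(n)-n^+|\le\Gamma_t$, and $\Gamma_t$ has an exponential tail uniformly in $t$. Monotonicity gives
\[
W_t(n)\le W_t^*(n)+\Gamma_0\le n^++\Gamma_0+\Gamma_t .
\]
Since $f_t-n_t^+=\min(f_t,g_t)$, this proves c).
\end{proof}

\subsection{Equilibria}
\begin{theorem}[Equilibria at every density]\label{t:eq}
There is $\theta_0>0$, depending only on $q$ and $j$, such that the following holds for all $\rho\in[0,K]$.
\begin{itemize}
\item[a)] If the process starts from $\beta_\rho$, then for all $t\ge0$, $n\ge1$ and $|\theta|\le\theta_0$,
\begin{equation}\label{subg}
\E\exp\Big(\theta\sum_{x=1}^n(\eta_x(t)-\rho)\Big)\le e^{C\theta^2n}.
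\end{equation}
\item[b)] There is exactly one translation invariant stationary measure $\nu_\rho$ whose empirical density is almost surely $\rho$. It satisfies \eqref{subg}. The $\nu_\rho$ are the extremal translation invariant stationary measures.
\item[c)] The flux $G(\rho)=\int(R_0-L_0)\,d\nu_\rho$ is concave and $4$-Lipschitz. It vanishes at $0$ and $K$ and is positive in between.
\end{itemize}
\end{theorem}

\subsection{Fluctuations of the current}
Let $v(\rho)$ be the right derivative of $G$. Let $\mu=-G''$, a finite measure on $(0,K)$. Put
\[
\Lambda(\rho)=1+\frac1\rho+\frac1{K-\rho}+\sup_{\delta>0}\frac{\mu([\rho-\delta,\rho+\delta])}{\delta}.
\]
The Hardy--Littlewood inequality gives
\begin{equation}\label{weak}
|\{\rho:\Lambda(\rho)>\lambda\}|\le C/\lambda ,
\end{equation}
so $\Lambda$ is finite almost everywhere. The next two theorems are the main results of the paper. They hold for every $q\in(0,1)$ and $j\in\mathbb N/2$.

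\begin{theorem}[Upper bound]\label{t:upper}
Let $\Lambda(\rho)<\infty$ and $v=v(\rho)$. Start the process from $\nu_\rho$, or from any homogeneous product measure with density $\rho$. Then for all $t\ge1$,
\[
\big\|h_t(vt)-t\,(G(\rho)-\rho v)\big\|_4\le C\,(\Lambda(\rho)\,t)^{1/3}.
\]
\end{theorem}

\begin{theorem}[The exponent $1/3$ is attained]\label{t:lower}
Let $\sigma_t(\rho)$ be the standard deviation of $h_t(v(\rho)t)$ for the process started from $\beta_\rho$.
\begin{itemize}
\item[a)] For all large $t$,
\[
t/C\le\int_0^K\sigma_t(\rho)^3\,d\rho\le Ct\log t .
\]
\item[b)] If $v$ is differentiable at $\rho\in(0,K)$ and $v'(\rho)\ne0$, then
\[
0<\liminf_{t\to\infty}t^{-1/3}\sigma_t(\rho)\le\limsup_{t\to\infty}t^{-1/3}\sigma_t(\rho)<\infty .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The derivative $v'$ exists almost everywhere, but we do not exclude that $\mu$ is singular. This is why b) carries a hypothesis, while a) does not.
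\end{remark}

\section{Construction of the equilibria}\label{s:eq}

\subsection{Insertion of one period}
Consider the slot process at a fixed time $t$. For $d\in\{0,K,2K,\dots\}$ let $D_d=H_t(d)-H_t(0)$ be the number of holes in $(0,d]$. Let $\xi$ be an independent binomial$(K,1-p)$ variable. Periodicity and conservation of particles give $\E D_{d+K}=\E D_d+\E\xi$.

\begin{proposition}\label{p:insert}
For all $n\in\Z$,
\begin{equation}\label{insert}
\E(n-D_{d+K})^+\le\E(n-D_d-\xi)^++C\,\E\,\tau^{|D_d-n|}.
\end{equation}
The constant does not depend on $t$, $d$, $p$ or the rates $r_z$.
\end{proposition}

\begin{proof}
Fix $0\le n\le d$ and put $\varepsilon=\E\,\tau^{|D_d-n|}$. Start the marked dual process, independently of $H$, from
\[
x_i=i\quad(i\le0),\qquad x_i=d-n+i\quad(1\le i\le n),\qquad b=0 .
\]
Evaluate \eqref{Phi} with $H$ at time $s$ and the dual process at time $t-s$. Let $M^{e,c}(s)$ be the expectation of the associated minimum in \eqref{softmin}, so that
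\[
M^{e,c}(s)=\sum_k\big(\E\,\Phi^{e,c}_k-\one_{\{k<0\}}\big).
\]
For a given dual state, $\Phi^{e,c}_k$ is bounded and depends on finitely many heights, because the product over the packed left tail depends only on the height at its right end. The number of heights involved, and the total jump rate of the dual process, have all moments. Hence
\[
\frac d{ds}\,\E\,\Phi^{e,c}_k=-\E\,(\mathcal L'-\mathcal L)\Phi^{e,c}_k .
\]

\smallskip\noindent{\em Step 1: the cost of a twist.}
When the marker is active and $x_b=z$, define for $c\ge2$
\[
S_c=\sum_kQ(z,b+k)\,\hat\Phi^{0,c}_k .
\]
By Lemma~\ref{l:chain}, $0\le S_c\le S_{c+1}$. Put $I_c=\int_0^t\E[r_zS_c;\ \text{active}]\,ds$. By \eqref{nogap},
\begin{equation}\label{cost1}
M^{0,c}(0)-M^{0,c}(t)=\begin{cases}0,&c=0,1,\\ (1-\tau^c)(\tau-\tau^c)\,I_c\ge0,&c\ge2.\end{cases}
\end{equation}

\smallskip\noindent{\em Step 2: the cost of a gap.}
We claim that
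\begin{equation}\label{cost2}
M^{K,2}(0)-M^{K,2}(t)\le C\,I_{K+2}.
\end{equation}
Fix $s$ and an active dual state. We average each of the two terms of \eqref{gap} over $H$, after summing over $k$.

The first term is
\[
\sum_kQ(z,b+k)\prod_{i<b}F(x_i,i+k)\prod_{i>b+1}F(x_i+K,i+k-2).
\]
Starting with the rightmost factor, move each slot $x_i+K$ to the right until it reaches $x_{i+K}$. If $i+K>n$, send it to $+\infty$, where its factor tends to $1$. By Lemma~\ref{l:move} and dominated convergence, the expectation does not decrease. The last product becomes $\prod_{i>b+1+K}F(x_i,i+k-2-K)$.

Only values of $k$ with $H(z-1)\ge b+k$ contribute, by Lemma~\ref{l:chain}. For these $k$, each missing factor $F(x_i,i+k-2-K)$ with $b+1<i\le b+1+K$ is at least $1-\tau$. So the first term has expectation at most $(1-\tau)^{-K}\E S_{K+2}$.

The second term, summed over $k$, is a function of $a$ alone. Translating by $-K$, it has the same expectation as
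\[
\sum_kQ(z,b+k-2)\prod_{i<b}F(x_i-K,i+k)\prod_{i>b+1}F(x_i,i+k-2).
\]
Move the slots $x_i-K$ to $x_i$ for $i=b-1,b-2,\dots$ in turn. By Lemma~\ref{l:move} and dominated convergence, the expectation is at most $\tau^4\,\E S_2\le\E S_{K+2}$. This proves \eqref{cost2}.

\smallskip\noindent{\em Step 3: the values at $s=0$.}
For $e=0$ the minimum in \eqref{softmin} has the form $\min(m_L,m_R+c)$, where $m_L$ and $m_R$ come from the two sides of the marker. Hence
\begin{equation}\label{conc}
c\mapsto M^{0,c}(0)\quad\text{is concave.}
\end{equation}
At time $0$ the slots are independent. A gap therefore inserts the $K$ fresh slots $(x_b,x_b+K]$. Their holes raise all heights on the right by a copy of $\xi$, and nothing else changes in law relative to $H_0(x_b)$. Thus
\begin{equation}\label{fresh}
M^{K,2}(0)=\E\,M^{0,2+\xi}(0).
\end{equation}

\smallskip\noindent{\em Step 4: the values at $s=t$.}
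Let $0\le c\le K+2$, and put $A=H_t(0)$ and $B=H_t(d+e)-n+c$. Consider the levels $H(z_i)-n_i$ at occupied slots in \eqref{softmin}. For $i\le0$ they run once through $A,A+1,\dots$. For $i\ge1$ they run once through $B,\dots,B'-1$, where $B'=H_t(d+e-n)+c\ge\max(A,B)$. In particular $m\le\min(A,B)$.

Let $\Gamma=\max_{l\ge0}(Y_l-l)$, so that $\Gamma\ge0$ and $P(\Gamma\ge y)\le\tau^y/(1-\tau)$. Adding the levels $B',B'+1,\dots$ to the second family changes the mean of $m$ by at most $E(\Gamma-|A-B|)^+$. It turns $m$ into $\min(A-\Gamma,B-\Gamma')$, with $\Gamma'$ an independent copy of $\Gamma$. The mean of the latter is $\min(A,B)-E\Gamma+O(\tau^{|A-B|})$. Since $|D_{d+e}-D_d|\le K$, we obtain
\begin{equation}\label{ends}
M^{e,c}(t)=\E H_t(0)-E\Gamma-\E(n-c-D_{d+e})^++O(\varepsilon).
\end{equation}

\smallskip\noindent{\em Step 5: conclusion.}
Write $V(c)=M^{0,c}(t)$. By \eqref{cost1} and \eqref{conc},
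\[
I_{K+2}\le C\big[V(0)+(K+2)(V(1)-V(0))-V(K+2)\big].
\]
The function $c\mapsto(n-c-D_d)^+$ is affine on $[0,K+2]$ unless $|D_d-n|\le K+2$. So \eqref{ends} gives $I_{K+2}\le C\varepsilon$. Combining \eqref{cost2}, \eqref{fresh} and \eqref{cost1},
\[
M^{K,2}(t)\ge\E\,M^{0,2+\xi}(0)-C\varepsilon\ge\E\,V(2+\xi)-C\varepsilon .
\]
By \eqref{ends}, this is \eqref{insert} with $n-2$ in place of $n$.

We have proved \eqref{insert} for $-2\le n\le d-2$. For $n\le0$ its left side vanishes. For $n>d-2$, equality of the means shows that the first expectation exceeds the second by at most
\[
\E(D_{d+K}-n)^+\le(K+2)\,\P(D_d>n-K).
\]
On the last event $|D_d-n|\le K+2$, so \eqref{insert} holds in this case too.
\end{proof}

\subsection{Proof of Theorem~\ref{t:eq}}
{\em Item a).} The cases $\rho=0,K$ are trivial. For bounded integer variables $U,U'$ with equal means, and any function $\varphi$ with second difference $\Delta\varphi$,
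\[
\E\varphi(U)-\E\varphi(U')=\sum_n\Delta\varphi(n)\,\big[\E(n-U)^+-\E(n-U')^+\big].
\]
Take $\varphi(n)=e^{\theta n}$ with $|\theta|\le\theta_0=\min(1,\frac12\log\frac1\tau)$. Then $0\le\Delta\varphi\le C\theta^2\varphi$, and \eqref{insert} gives
\[
\E e^{\theta D_{d+K}}\le\big(\E e^{\theta\xi}+C\theta^2\big)\,\E e^{\theta D_d}\le e^{\theta\E\xi+C\theta^2}\,\E e^{\theta D_d}.
\]
Iterate from $D_0=0$, and let $N\to\infty$ in Proposition~\ref{p:basic}\,b). This proves \eqref{subg}.

\smallskip\noindent{\em Item b).} Any limit point of the time averages of the process started from $\beta_\rho$ is stationary and translation invariant, and satisfies \eqref{subg}. Its empirical density is therefore almost surely $\rho$.

Uniqueness is the classical coupling argument \cite{Lig}. Two such measures have a stationary, translation invariant coupling $(\eta,\zeta)$ under common clocks. No update increases the number of discrepancies. Adjacent discrepancies of opposite signs annihilate at a positive rate. A discrepancy moves at a positive rate onto a neighbouring site where $\eta$ and $\zeta$ agree. By stationarity and induction on the distance, opposite discrepancies never coexist. So $\eta$ and $\zeta$ are ordered, and equality of their densities gives $\eta=\zeta$.

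The empirical density is conserved. Hence every translation invariant stationary measure is a mixture of the $\nu_\rho$, and each $\nu_\rho$ is extremal. Starting from ordered binomial configurations, we also obtain ordered stationary couplings of any finite family of the $\nu_\rho$.

\smallskip\noindent{\em Item c).} The Lipschitz bound follows from the ordered coupling. We have $1-\tau<\log\frac1\tau<\frac1\tau-1$, and $R_0+L_0>0$ with positive probability when $0<\rho<K$. Therefore
\[
G(\rho)\log\tfrac1\tau>(1-\tau)\,\E[R_0-L_0/\tau]=(1-\tau)\,\E[\alpha(\eta_0)+\alpha(K-\eta_0)-1]\ge0,
\]
where the last step uses $\alpha(m)\ge m/K$.

By extremality, the process $h^r$ started from $\nu_r$ is ergodic under space-time shifts. So $t^{-2}\sum_{0\le x<t}(h^r_t(x)-h^r_0(x))\to G(r)$ in probability. With \eqref{subg}, this gives $h_t^r(wt)/t\to G(r)-rw$ in probability for each $w$.

Let $r_1<r<r_2$, and take the ordered coupling. Almost surely, $h_0^r\ge\min(h^{r_1}_0,h^{r_2}_0)-Z$ for some finite $Z$. Proposition~\ref{p:basic}\,a) and c) now give
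\[
G(r)-rw\ge\min_{i=1,2}\,(G(r_i)-r_iw).
\]
Choosing $w=(G(r_2)-G(r_1))/(r_2-r_1)$ proves concavity.\qed

\section{The upper bound}\label{s:upper}
Fix $\rho$ with $\Lambda=\Lambda(\rho)<\infty$, and put $v=v(\rho)$ and $\gamma(r)=G(r)-vr$. Then $|v|\le4$ and $|\gamma'(r)|\le\Lambda|r-\rho|$ almost everywhere. For a process of density $r$, define the centred height in the moving frame, and a length scale, by
\[
\hat h_s(y)=h_s(vs+y)-s\gamma(r)+ry,\qquad u(r,t)=(\Lambda t)^{2/3}+\Lambda t\,|r-\rho| .
\]
Let $h^r$ denote the stationary process. Fix $T\ge1$ and set
\[
A=1\vee\sup\Big\{\frac{\|\hat h^r_t(0)\|_4}{\sqrt{u(r,t)}}:\ r\in[0,K],\ 1\le t\le T\Big\}<\infty .
\]
We shall show that $A\le CA^{1/3}$.

\subsection{Maximal inequalities}
Under $\nu_r$, by \eqref{subg}, and also under any homogeneous product measure of density $r$,
\begin{equation}\label{incr}
\|\hat h_0(y)-\hat h_0(y')\|_8\le C|y-y'|^{1/2}\qquad(y,y'\in\Z).
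\end{equation}
Dyadic chaining turns \eqref{incr} into
\begin{equation}\label{maxx}
\Big\|\max_{|y|\le n}|\hat h_0(y)|\Big\|_8\le C\sqrt n\qquad(n\ge1).
\end{equation}
Similarly, for $1\le t\le T$ and any $y$,
\begin{equation}\label{maxt}
\Big\|\sup_{s\le t}|\hat h^r_s(y)-\hat h^r_0(y)|\Big\|_4\le CA\sqrt{u(r,t)} .
\end{equation}
Indeed, divide $[0,t]$ into $2^l$ equal intervals of length at least $1$. By stationarity each increment has norm at most $CA2^{-l/3}\sqrt{u(r,t)}$. The largest one has norm at most $2^{l/4}$ times this, which is summable in $l$. The oscillations inside the finest intervals are bounded by Poisson variables. They contribute at most $Ct^{1/4}$.

\subsection{Locality}
\begin{lemma}\label{l:local}
Let $1\le t\le T$, $\ell\ge20u(r,t)$ and $\delta=\ell/(20\Lambda t)$. Let $h$ be a stationary process of density $r$. Let $\tilde h$ be a second process, with $\tilde h_0(0)=h_0(0)=0$, such that one of the following holds.
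\begin{itemize}
\item[(i)] $\tilde h$ is stationary with density $r$, and has the same clocks as $h$ in the region $|x-vs|\le4\ell+1$.
\item[(ii)] $\tilde h$ has the same clocks as $h$ everywhere, and $\tilde h_0(y)+ry-w(y)$ satisfies \eqref{incr}. Here $w$ is deterministic, vanishes for $|y|\le4\ell$, and obeys $|w(y)|\le\delta|y|/40$.
\end{itemize}
Then for all $a>0$,
\begin{equation}\label{local}
\P\big(|\tilde h_t(vt)-h_t(vt)|>a\big)\le C\,\frac{\ell^4}{a^8}+C\,\frac{(A\Lambda t)^4}{\ell^6}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\max_{|y|\le4\ell}|\tilde h_0(y)-h_0(y)|$. By \eqref{maxx}, $\|Z\|_8\le C\sqrt\ell$. If $\ell>10t$, Proposition~\ref{p:basic}\,a) gives $|\tilde h_t(vt)-h_t(vt)|\le Z$ outside an event of probability $Ce^{-\ell}$, and \eqref{local} follows.

Assume $\ell\le10t$. Then $|r-\rho|+\delta\le\ell/(10\Lambda t)\le1/\Lambda$, so that $r\pm\delta\in[0,K]$. Put $\kappa=\delta\ell\ge20$ and $B=\lceil\kappa\rceil\le1.05\,\kappa$. We have
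\begin{equation}\label{drift}
t\,|\gamma(r\pm\delta)-\gamma(r)|\le\kappa/10,\qquad u(r\pm\delta,t)\le\ell .
\end{equation}
Let $h^\pm$ be stationary processes of densities $r\pm\delta$, centred at these densities. Take them ordered with respect to $h$ and driven by its clocks. Let $\Omega$ be the event that
\begin{itemize}
\item $|\hat h_0(y)|\le\delta\max(|y|,\ell)/20$ for all $y$, for each of $h$, $h^\pm$ and $\tilde h$;
\item $|\hat h_s(y)|\le\kappa/20$ for $s\le t$ and $y\in\{0,\pm4\ell\}$, for $h$ and $h^\pm$, and in case (i) also for $\tilde h$.
\end{itemize}
Apply \eqref{maxx} on dyadic ranges of $y$, and \eqref{maxt}. This gives
\[
\P(\Omega^c)\le C\,(A\sqrt\ell/\kappa)^4\le C\,(A\Lambda t)^4/\ell^6 .
\]

Using the clocks of $h$, run the processes $g^\pm=h^\pm+B$ and the process $f$ started from
\[
f_0=\max(h_0,\ h_0^+-3B,\ h_0^--3B).
\]
By monotonicity $f\ge\max(h,h^+-3B,h^--3B)$ at all times. On $\Omega$, the definitions and \eqref{drift} give:
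\begin{enumerate}
\item $f_0(y)=h_0(y)$ for $|y|\le2\ell$;
\item $\min(g_0^+,g_0^-)(y)\le\min(h_0,\tilde h_0)(y)$ for $|y|\ge2\ell$;
\item $f_0(y)\ge\tilde h_0(y)$ for $|y|\ge4\ell$;
\item in case (i), $f_s\ge\tilde h_s$ at $x=vs\pm4\ell$ for all $s\le t$;
\item $g^\pm_t(vt)\ge h_t(vt)+0.8\,\kappa$.
\end{enumerate}

The configuration of $f_0$ lies between those of $h_0^-$ and $h_0^+$, so Proposition~\ref{p:basic}\,c) can be applied twice. By 1 and 2, $h_0\ge\min(f_0,g_0^+,g_0^-)$. Hence, on $\Omega$,
\[
h_t(vt)\ge\min(f_t,g_t^+,g_t^-)(vt)-\Gamma,
\]
where $\Gamma\ge0$ has an exponential tail. If $\Gamma<0.8\,\kappa$, then 5 forces $f_t(vt)\le h_t(vt)+\Gamma$. The contrary event has probability at most $C\kappa^{-4}$.

Next, $\tilde h_t(vt)\le f_t(vt)+Z$ on $\Omega$. In case (i) this follows from 4 and monotonicity in the region $|x-vs|\le4\ell$. In case (ii) it follows from 3 and monotonicity on the whole line. Altogether, $\tilde h_t(vt)\le h_t(vt)+Z+\Gamma$ outside an event whose probability is bounded by the last term of \eqref{local}.

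In case (i) the opposite bound follows by exchanging $h$ and $\tilde h$. In case (ii), item 2 gives $\tilde h_0\ge\min(h_0,g_0^+,g_0^-)-Z$. Proposition~\ref{p:basic}\,c) and item 5 then give $\tilde h_t(vt)\ge h_t(vt)-Z-\Gamma'$ on $\Omega$, where $\Gamma'$ has an exponential tail. Markov's inequality for the eighth moments completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:upper}}
Fix $r$ and $1\le t\le T$. Let $h^{(1)}$ and $h^{(3)}$ be independent stationary processes of density $r$, and let $\ell\ge20u(r,t)$ be an integer. Let $h^{(2)}$ have the initial data of $h^{(3)}$. Give it the clocks of $h^{(1)}$ in the region $|x-vs-10\ell|\le4\ell+1$, and those of $h^{(3)}$ elsewhere. It is again a stationary process. Put
\[
J^{(i)}(y)=h_t^{(i)}(vt+y)-h_0^{(i)}(y),
\]
and compare consecutive terms of the sequence
\[
J^{(1)}(0),\quad J^{(1)}(10\ell),\quad J^{(2)}(10\ell),\quad J^{(2)}(0),\quad J^{(3)}(0).
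\]
The first and third differences are differences of two particle numbers in intervals of length $10\ell$. By \eqref{incr} their $L^8$ norms are at most $C\sqrt\ell$. Lemma~\ref{l:local}\,(i) applies to the second difference, after a translation, and to the fourth. So $\P(|J^{(1)}(0)-J^{(3)}(0)|>a)$ is bounded by the right side of \eqref{local}.

This probability does not depend on $\ell$. Choose $\ell=\lceil\max(20u(r,t),(A\Lambda t)^{2/5}a^{4/5})\rceil$. Then
\begin{equation}\label{tail}
\P\big(|J^{(1)}(0)-J^{(3)}(0)|>a\big)\le C\Big(\frac{\sqrt{u(r,t)}}a\Big)^8+C\Big(\frac{(A\Lambda t)^{1/3}}a\Big)^{24/5}.
\end{equation}
Both exponents exceed $4$. The two variables are independent and have the same law, with mean $t\gamma(r)+O(1)$. Hence $\|\hat h^r_t(0)\|_4\le CA^{1/3}\sqrt{u(r,t)}$.

It follows that $A\le CA^{1/3}$, and so $A\le C$ uniformly in $T$. Taking $r=\rho$ proves the theorem for $\nu_\rho$. For a product measure, apply Lemma~\ref{l:local}\,(ii) with $r=\rho$ and $w=0$, and choose $\ell$ as in \eqref{tail}. The two heights then differ by at most $C(\Lambda t)^{1/3}$ in $L^4$.\qed

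\section{The lower bounds}\label{s:lower}

\subsection{Comparison of two densities}
\begin{lemma}\label{l:two}
Let $\rho<\rho'$ lie in a compact subset of $(0,K)$, and put $\ell=\lfloor v(\rho)t\rfloor-\lfloor v(\rho')t\rfloor$. There is $c>0$, depending only on $K$ and the compact set, such that for all integers $1\le n\le\ell$,
\[
c\sqrt n\le2\sigma_t(\rho)+2\sigma_t(\rho')+4(\rho'-\rho)\,n .
\]
\end{lemma}
\begin{proof}
Couple the processes started from $\beta_\rho$ and $\beta_{\rho'}$ so that $\eta\le\eta'$. Let $N_s(y)$ and $N'_s(y)$ be their centred particle numbers in $(y,y+n]$ at time $s$. Put $x=\lfloor v(\rho)t\rfloor$. The law of $h_t(x+y)-h_0(y)$ does not depend on $y\in\Z$, and likewise for the second process with $x-\ell$ in place of $x$. Hence
\[
\|N_t(x)-N_0(0)\|_1\le2\sigma_t(\rho),\qquad\|N_t'(x)-N_0'(\ell)\|_1\le2\sigma_t(\rho').
\]
The ordering gives $\|N'_s(y)-N_s(y)\|_1\le2(\rho'-\rho)n$ for all $s$ and $y$. So the right side of the claim bounds $\|N_0(0)-N_0(\ell)\|_1$. These two variables are independent centred binomials, and the norm is at least $c\sqrt n$.
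\end{proof}

\subsection{Proof of Theorem~\ref{t:lower}\,a)}
For the upper bound, Theorem~\ref{t:upper} and the trivial estimate $\sigma_t\le Ct$ give $\sigma_t^3\le Ct\min(\Lambda,t^2)$. Now integrate, using \eqref{weak}.

For the lower bound, $G$ is not affine by Theorem~\ref{t:eq}\,c), so $\mu\ne0$. Choose a short half-open interval $J$ with $\mu(J)>0$ that lies well inside $(0,K)$. Call a dyadic subinterval $I$ of $J$ {\em heavy} if $t\mu(I)>|I|^{-2}$. Let $n_\delta$ be the number of heavy intervals of length $\delta$.

For large $t$ the interval $J$ is heavy, while sufficiently short intervals are not. So the maximal non-heavy intervals partition $J$, and each of them has a heavy parent. Therefore
\begin{equation}\label{count}
t\mu(J)\le8\sum_\delta n_\delta\,\delta^{-2}.
\end{equation}

Let $I$ be heavy with length $\delta$. Take $\rho$ and $\rho'$ in the intervals of length $\delta$ adjacent to $I$ on the left and on the right. Then $\rho'-\rho\le3\delta$ and $\ell\ge\delta^{-2}-1$. Apply Lemma~\ref{l:two} with $n=\lfloor c_1\delta^{-2}\rfloor$ for a small constant $c_1$. We have $n\ge1$ if $J$ was chosen short enough. This gives $\sigma_t(\rho)+\sigma_t(\rho')\ge2c_2/\delta$ for some $c_2>0$.

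Hence $\sigma_t\ge c_2/\delta$ on the whole of one of the two adjacent intervals. It follows that $n_\delta\,\delta\le2\,|\{\sigma_t\ge c_2/\delta\}|$. Substituting in \eqref{count} and summing a geometric series,
\[
t\mu(J)\le16\sum_\delta\delta^{-3}\,|\{\sigma_t\ge c_2/\delta\}|\le C\int_0^K\sigma_t(\rho)^3\,d\rho .\qed
\]

\subsection{Proof of Theorem~\ref{t:lower}\,b)}
In this proof constants may depend on $\rho$, but not on $M$ or $t$. The hypothesis implies $\Lambda<\infty$, so the upper bound is Theorem~\ref{t:upper}. It also implies that $\gamma(\rho)-\gamma(r)\ge\lambda(r-\rho)^2$ for $r$ near $\rho$, with some $\lambda>0$.

Fix a large $M$. For large $t$, put
\[
r=\rho+Mt^{-1/3},\qquad\ell=800\,\Lambda Mt^{2/3}.
\]
Then $\ell\ge20u(r,t)$, and $\delta=40(r-\rho)$ in Lemma~\ref{l:local}. Let $\tilde\P$ be the law of the process with independent binomial initial data, of density $r$ on $|x|\le4\ell+1$ and of density $\rho$ elsewhere. This process satisfies hypothesis (ii) of that lemma. From \eqref{local} and the bound $\|\hat h^r_t(0)\|_4\le C\sqrt{u(r,t)}$ we get
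\[
\tilde\P\big(|h_t(vt)-t\gamma(r)|>2Mt^{1/3}\big)\le CM^{-2}\le\tfrac12 .
\]
So the event
\[
\mathcal E=\big\{h_t(vt)\le t\gamma(\rho)-(\lambda M^2-2M)\,t^{1/3}\big\}
\]
has $\tilde\P$-probability at least $\frac12$.

Let $\P$ be the law of the process started from $\beta_\rho$. The density $d\tilde\P/d\P$ has second moment at most $\exp(C(r-\rho)^2\ell)\le e^{CM^3}$. The Cauchy--Schwarz inequality gives $\P(\mathcal E)\ge\frac14e^{-CM^3}$.

By Theorem~\ref{t:upper}, $|\E h_t(vt)-t\gamma(\rho)|\le Ct^{1/3}$. If $M$ is large enough, then on $\mathcal E$ the current is at least $t^{1/3}$ below its mean. Hence $\sigma_t(\rho)^2\ge\frac14e^{-CM^3}t^{2/3}$ for all large $t$.\qed

\end{document}
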